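\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\X}{\mathsf X}
\newcommand{\Y}{\mathsf Y}
\newcommand{\PP}{\mathrm P}
\newcommand{\PE}{\mathrm E}
\newcommand{\R}{\mathbb R}
\newcommand{\1}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\tv}[1]{\left\|#1\right\|}
\newcommand{\Law}{\operatorname{Law}}
\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}{Definition}
\newtheorem{example}{Example}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\begin{document}
\title[The filter inherits the mixing rate of the signal]{The filter of a general state-space hidden Markov chain inherits the mixing rate of the signal: a regeneration approach}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the filter forgets its initial condition exponentially fast whenever the signal is geometrically ergodic and the likelihood is positive. Nothing else is assumed about the transition kernel or the likelihood. If the likelihood may vanish, the filter either fails to forget or forgets exponentially fast, and a finite-horizon criterion decides which. If the signal mixes at a subgeometric rate $1/r(n)$, the filter forgets at rate $1/r(\theta n)$ for every $\theta<1/2$, and the constant $1/2$ cannot be increased. The method also covers misspecified observations, within limits that we discuss, and non-ergodic state-space models without tail conditions on the noise.
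\end{abstract}
\maketitle

\section{Introduction and Notation}

Let $\{X_k\}_{k\ge0}$ be a Markov chain, the \emph{signal}, with transition kernel $Q$ on a standard Borel space $\X$. The \emph{observations} $\{Y_k\}_{k\ge0}$ take values in a standard Borel space $\Y$. Given the signal they are independent, and $Y_k$ has density $g(X_k,\cdot)$ with respect to a $\sigma$-finite measure $\mu$, where $g:\X\times\Y\to[0,\infty)$ is measurable. We write $y_{i:j}=(y_i,\dots,y_j)$. The law of the model with $X_0\sim\xi$ is $\PP_\xi$, and $\PP^Y_\xi$ is the corresponding law of the observation sequence. The \emph{filter} is
\[
\phi_{\xi,n}(A)=\frac{\int\xi(dx_0)g(x_0,y_0)\prod_{i=1}^nQ(x_{i-1},dx_i)g(x_i,y_i)\,\1_A(x_n)}{\int\xi(dx_0)g(x_0,y_0)\prod_{i=1}^nQ(x_{i-1},dx_i)g(x_i,y_i)} .
\]
We ask how fast $\tv{\phi_{\xi,n}-\phi_{\xi',n}}$ tends to zero, where $\tv{\nu-\nu'}=\sup_A|\nu(A)-\nu'(A)|$.

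The classical exponential bounds \cite{AZ,DG} require $Q(x,\cdot)$ to lie between two multiples of a fixed measure. This was relaxed in \cite{CL,LO}. Douc, Moulines and Ritov \cite{DMR} coupled two copies of the conditional chain, and obtained exponential forgetting from a pairwise drift condition on the forward smoothing kernels. These kernels depend on the whole observation record. The condition is verified in \cite{DMR} for scalar linear models with Gaussian or strongly log-concave noise, where it holds for every record.

A second line of work \cite{KV,DFMP,DGLM,GW} uses local Doeblin sets, on which $Q$ is bounded both above and below. Its general theorems also need a strong drift or a likelihood that decays at infinity, together with logarithmic integrability conditions. McDonald and Y\"uksel \cite{MY} obtain an exponential rate when the Dobrushin coefficients of the two kernels are large enough. Recent quantitative results concern finite state spaces \cite{LS,Me} and linear models \cite{NP}.

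The qualitative problem has a much cleaner answer. Van Handel \cite{vH09} proved that the filter forgets as soon as the signal is ergodic in total variation and $g>0$; see also \cite{TvH}. As noted in \cite{OKB}, that proof gives no rate, even when the signal has one. We know of no earlier result that supplies a rate in this generality. The following noisy version of Kaijser's example \cite{Ka} (compare \cite[Example 1]{DMR}) shows what cannot be expected.

\begin{example}\label{ex:K}
Let $\{e_k\}$ be independent uniform signs, $X_k=(e_{k-1},e_k)$ and $Y_k=e_{k-1}e_k\zeta_k$. The $\zeta_k$ are independent signs, equal to $-1$ with probability $\varrho\in[0,1/2]$. The signal forgets its starting point in two steps. Given $Y_{0:n}$, the sign $e_0$ is uniform, and the products $e_{k-1}e_k$ are independent with means $(1-2\varrho)Y_k$. Hence the filter started from $X_0$ and the stationary filter are at distance $\frac12(1-2\varrho)^{n-1}$. There is no forgetting when $\varrho=0$. When $\varrho>0$ the exponent can be arbitrarily small, so it cannot be bounded in terms of $Q$ alone.
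\end{example}

We show that, apart from the value of the exponent, the filter does inherit the rate of the signal. A geometrically ergodic signal and a positive likelihood give exponential forgetting (Theorem~\ref{th:geo} and Corollary~\ref{cor}). For observations drawn from the model, this removes the pairwise drift condition of \cite{DMR} and all the auxiliary conditions listed above. Subgeometric rates are inherited up to a factor two in time (Theorem~\ref{th:sub}), and this factor is sharp. Positivity of $g$ is needed only to guarantee that the filter forgets at all, a property that we characterize in Theorem~\ref{th:crit}.

The proof has two stages. We first show that the conditional chain can regenerate inside a long block of time, with a probability that depends on the observations and on the two end points of the block. Two conditionally independent copies that regenerate in the same block have the same future in law. If each copy can regenerate in clearly more than half of the blocks, the two have many such blocks in common.

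We then bound the posterior probability that \emph{one} copy has too few such blocks. The average of this posterior probability is a prior probability, so a deviation inequality for the unconditional chain is enough. In particular, we never bound the normalizing constant of the filter from below, which is the step that calls for tail conditions in \cite{DFMP,DGLM}.

\section{Notations and definitions}

For a fixed record $y$ and $i<j$, let
\[
K_{i,j}(x_i,A)=\int\prod_{k=i+1}^jQ(x_{k-1},dx_k)g(x_k,y_k)\,\1_A(x_j),
\]
and let $K_{i,i}$ be the identity. The density of $Y_{0:n}$ under $\PP_\xi$ is
\[
Z_{\xi,n}=\int\xi(dx)g(x,y_0)K_{0,n}(x,\X).
\]
We call $y_{0:n}$ \emph{admissible} for $\xi$ if $0<Z_{\xi,n}<\infty$. In that case $\PP_\xi(\,\cdot\mid y_{0:n})$ denotes the posterior law of $X_{0:n}$ given by Bayes' formula. It is the law of an inhomogeneous Markov chain, and its last marginal is $\phi_{\xi,n}$. A subscript $x$ stands for $\delta_x$.

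On standard Borel spaces, Lebesgue decompositions, densities and disintegrations of finite kernels can be chosen jointly measurable in all parameters \cite[Chapter 1]{Kal}. We always take such versions.

\begin{defi}[Mixing coefficients]
If $\pi$ is an invariant probability for $Q$, set
\[
\beta(n)=\int\pi(dx)\tv{Q^n(x,\cdot)-\pi},\qquad
\beta^Y(n)=\int\pi(dx)\,\PE_x\tv{\phi_{x,n}-\phi_{\pi,n}} .
\]
\end{defi}

Equivalently, $\beta^Y(n)$ is the mean distance under $\PP_\pi$ between $\Law(X_0,X_n\mid Y_{0:n})$ and the product of its marginals. By convexity, $\PE_\xi\tv{\phi_{\xi,n}-\phi_{\pi,n}}\le C\beta^Y(n)$ whenever $\xi\le C\pi$. If $g(x,y)$ does not depend on $x$, then $\phi_{\xi,n}=\xi Q^n$ and $\beta^Y=\beta$.

The observations need not come from the model. Throughout, $\PP_\star$ is a law on $\Y^{\mathbb N}$ under which $Y_{0:n}$ has a density $f_n$ with respect to $\mu^{\otimes(n+1)}$.

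\begin{defi}[Divergence rate]
The divergence rate of $\PP_\star$ from $\PP^Y_\xi$ is the random variable
\[
h_\xi=\max\Big\{0,\ \limsup_n\frac1n\log\frac{f_n}{Z_{\xi,n}}(Y_{0:n})\Big\}\in[0,\infty].
\]
\end{defi}

On $\{h_\xi<\infty\}$, the record $Y_{0:n}$ is $\PP_\star$-a.s.\ admissible for $\xi$ for all large $n$.

\begin{lemma}\label{lem:div}
\begin{enumerate}
\item[(a)] Let $E_n$ be events determined by $(X_{0:n},Y_{0:n})$, with $\PP_\xi(E_n)=O(e^{-cn})$. Then $\PP_\star$-a.s.\ on $\{h_\xi<\infty\}$,
\[
\limsup_n n^{-1}\log\PP_\xi(E_n\mid Y_{0:n})\le h_\xi-c .
\]
\item[(b)] If $\PP_\star\ll\PP^Y_\xi$, then $h_\xi=0$, $\PP_\star$-a.s.
\item[(c)] If $g>0$ and $\tv{\xi_\star Q^n-\xi Q^n}\to0$, then $\PP^Y_{\xi_\star}\ll\PP^Y_\xi$.
\end{enumerate}
\end{lemma}

Part (c) is known from \cite{vH09}. The lemma is proved in Section~\ref{sec:proofs}.

\section{The coupling construction and splitting functions}

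\subsection{The coupling inequality}

\begin{defi}[Splitting]
A measurable function $\sigma:\X^2\to[0,1]$ \emph{splits} a kernel $K$ if
\[
\sigma(x,z)K(x,dz)=\alpha(x)\nu(dz)\qquad\text{for all }x,
\]
for some measurable $\alpha:\X\to[0,\infty)$ and some $\sigma$-finite measure $\nu$.
\end{defi}

This is Nummelin's splitting \cite{Nu}, applied to an unnormalized kernel. It involves only a lower bound on $K$, and $\sigma$ may be arbitrarily small.

\begin{thm}\label{th:path}
Let $y_{0:n}$ be admissible for $\xi$ and $\xi'$, and let $L,N\ge1$ satisfy $NL\le n$. For $1\le k\le N$, let $\sigma_k$ split $K_{(k-1)L,kL}$; it may depend on $y_{0:n}$. For $\delta\in(0,1)$ and $\eps\in(0,1/2)$, put
\[
E=\Big\{\#\{k\le N:\sigma_k(X_{(k-1)L},X_{kL})<\delta\}\ge(\tfrac12-\eps)N\Big\}.
\]
Then
\begin{equation}\label{eq:path}
\tv{\phi_{\xi,n}-\phi_{\xi',n}}\le(1-\delta^2)^{2\eps N}+\PP_\xi(E\mid y_{0:n})+\PP_{\xi'}(E\mid y_{0:n}).
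\end{equation}
\end{thm}

\begin{proof}
Draw $X_{0:n}$ and $X'_{0:n}$ independently from the two posterior laws. Given both paths, draw independent Bernoulli variables $d_k$ and $d'_k$, $k\le N$, with parameters $\sigma_k(X_{(k-1)L},X_{kL})$ and $\sigma_k(X'_{(k-1)L},X'_{kL})$. Let $T=\inf\{k:d_k=d'_k=1\}$, and let $\mathbb P$ denote the joint law.

Write $\mathbb P(T=k,X_n\in A,X'_n\in A')$ as an integral over the two paths. The requirement $T\ge k$ involves only the first $k-1$ blocks. The $k$-th block contributes $\alpha_k(x)\alpha_k(x')\nu_k(dz)\nu_k(dz')$, where $x,x'$ are its initial states and $z,z'$ its final states. By Tonelli's theorem the probability equals
\[
c_k\;\nu_kK_{kL,n}(A)\;\nu_kK_{kL,n}(A'),
\]
with $c_k$ independent of $A$ and $A'$. This is symmetric in $(A,A')$. Therefore $\mathbb P(T=k,X_n\in A)=\mathbb P(T=k,X'_n\in A)$, and $\tv{\phi_{\xi,n}-\phi_{\xi',n}}\le\mathbb P(T>N)$.

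If neither path lies in $E$, then both parameters are at least $\delta$ in at least $2\eps N$ blocks. Given such paths, $T>N$ has probability at most $(1-\delta^2)^{2\eps N}$.
\end{proof}

The cancellation by symmetry is the one used for local Doeblin sets in \cite{KV,DFMP}. Simultaneous renewals of two replicas are also used for disordered polymers in \cite{GT}.

\subsection{Splitting functions}

Suppose that $Q$ has an invariant probability $\pi$.

\begin{defi}[Splitting function and defect]
A \emph{splitting function of length $L$} is a measurable map $\sigma:\X\times\Y^{L+1}\times\X\to[0,1]$ such that $\sigma(\cdot,y_{0:L},\cdot)$ splits $K_{0,L}$ for every $y_{0:L}$. Its \emph{defect} is
\[
\PP_\pi\big(\sigma(X_0,Y_{0:L},X_L)=0\big).
\]
\end{defi}

\begin{prop}\label{prop:split}
Let $\ell\ge1$.
\begin{enumerate}
\item[(a)] If $g>0$, there is a splitting function of length $2\ell$ with defect at most $7\beta(\ell)$.
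\item[(b)] For any $g$, there is one with defect at most $14\beta^Y(\ell)$.
\end{enumerate}
\end{prop}

The proof is in Section~\ref{sec:split}.

\section{Ergodic signals}

\subsection{Main results}

In this section $Q$ has an invariant probability $\pi$ and $\beta(n)\to0$. The three theorems below are proved in Section~\ref{sec:main}.

\begin{thm}\label{th:crit}
The following are equivalent:
\begin{enumerate}
\item[(i)] $\beta^Y(n)\to0$;
\item[(ii)] $\beta^Y(\ell)<1/28$ for some $\ell\ge1$;
\item[(iii)] some splitting function has defect less than $1/2$;
\item[(iv)] there are splitting functions with arbitrarily small defect.
\end{enumerate}
They all hold if $g>0$.
\end{thm}

We then say that \emph{the filter forgets}. That $g>0$ implies (i) is van Handel's theorem, which receives a new proof here. For finite state spaces, stability was characterized by a rank-one condition in \cite{CvH}.

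The threshold in (iii) is sharp. In Example~\ref{ex:K} with $\varrho=0$, the indicator of $\{e_0=1\}$ is a splitting function of length one and defect $1/2$, and the filter does not forget.

\begin{thm}[Geometric rates]\label{th:geo}
Assume that $\beta(n)=O(e^{-c_0n})$ for some $c_0>0$, and that $g>0$ or, more generally, that the filter forgets. There is $c>0$, depending only on $Q$, $g$ and $c_0$, such that
\[
\beta^Y(n)=O(e^{-cn}).
\]
Moreover, let $\xi,\xi'$ satisfy $\tv{\xi Q^n-\pi}+\tv{\xi'Q^n-\pi}=O(e^{-c_0n})$. Then for every $\PP_\star$, almost surely on $\{h_\xi\vee h_{\xi'}<\infty\}$,
\[
\limsup_n\frac1n\log\tv{\phi_{\xi,n}-\phi_{\xi',n}}\le h_\xi\vee h_{\xi'}-c .
\]
\end{thm}

\begin{cor}\label{cor}
Assume that $g>0$ and that $\tv{Q^n(x,\cdot)-\pi}\le V(x)e^{-c_0n}$ for all $x$ and $n$, where $c_0>0$, $V$ is finite and $\pi(V)<\infty$. There is $c>0$ such that, for all $\xi,\xi'$ with $\xi(V)+\xi'(V)<\infty$ and every $\xi_\star$,
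\[
\limsup_n\frac1n\log\tv{\phi_{\xi,n}-\phi_{\xi',n}}\le-c,\qquad\PP_{\xi_\star}\text{-a.s.}
\]
\end{cor}

\begin{proof}
By dominated convergence, $\tv{\xi_\star Q^n-\pi}\to0$. Parts (c) and (b) of Lemma~\ref{lem:div} then give $h_\xi=h_{\xi'}=0$, and Theorem~\ref{th:geo} applies.
\end{proof}

The hypothesis on $Q$ in the corollary is the usual conclusion of a geometric Foster--Lyapunov condition \cite[Chapter 15]{MT}. Uninformative observations show that exponential convergence of the signal is necessary for a conclusion that holds for all positive $g$.

A \emph{subgeometric rate} is a function $r=e^\psi$, where $\psi:[0,\infty)\to[0,\infty)$ is non-decreasing and unbounded, and $\psi(t)/t$ is non-increasing with limit $0$. Examples are $\log(e+t)$, $(1+t)^\alpha$ with $\alpha>0$, and $e^{t^\alpha}$ with $0<\alpha<1$.

\begin{thm}[Subgeometric rates]\label{th:sub}
Assume that $\beta(n)=O(1/r(n))$ for a subgeometric rate $r$, and that $g>0$ or, more generally, that the filter forgets. Then for every $\theta\in(0,1/2)$,
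\[
\beta^Y(n)=O\big(1/r(\theta n)\big).
\]
Moreover, suppose that $\tv{\xi Q^n-\pi}+\tv{\xi'Q^n-\pi}=O(1/r(n))$, that $\PP_\star\ll\PP^Y_\xi$ and that $\PP_\star\ll\PP^Y_{\xi'}$. Then $r(\theta n)\tv{\phi_{\xi,n}-\phi_{\xi',n}}$ is bounded in $\PP_\star$-probability, and it is $o(\log^2n)$, $\PP_\star$-a.s.
\end{thm}

In particular, $\beta(n)=O(n^{-\alpha})$ implies $\beta^Y(n)=O(n^{-\alpha})$, for every $\alpha>0$. Uninformative observations show that this order is optimal.

\subsection{Examples}

\subsubsection{Conditioning can double the memory}
We show that Theorem~\ref{th:sub} fails for $\theta>1/2$, even with $g>0$. The idea is that one observation may be explained either by an event that the signal has stored for $m$ steps, or by one that it will store for the next $m$ steps.

Fix a subgeometric rate $r$ and put $q_m=1/(8m^3r(m))$ for $m\ge1$. Let $e^{m,+}_t$, $e^{m,-}_t$ and $\zeta^m_t$, for $t\in\mathbb Z$ and $m\geq1$, be independent Bernoulli$(q_m)$ variables. Define
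\begin{gather*}
X_t=\big(e^{m,\pm}_s:\ m\ge1,\ t-m\le s\le t\big),\\
Y_t=(Y_t^m)_{m\ge1},\qquad Y^m_t=e^{m,+}_t+e^{m,-}_{t-m}+\zeta^m_t \pmod 2 .
\end{gather*}
Since $\sum mq_m<\infty$, both are binary arrays with finitely many ones. This is a stationary hidden Markov chain on countable spaces, and $g>0$ with respect to counting measure.

For $n\ge1$, the states $X_0$ and $X_n$ share at most $2m$ coordinates of each index $m\ge n$, and no others. Replacing the shared coordinates of $X_n$ by independent copies gives
\[
\beta(n)\le4\sum_{m\ge n}mq_m\le1/r(n).
\]

Now $X_0$ contains $e^{m,-}_0$ and $X_{2m}$ contains $e^{m,+}_m$. The posterior law of these two bits depends only on $Y^m_m$. Write $q=q_m\le1/8$ and
\[
u=\PP(e^{m,+}_m=1,\,Y^m_m=1)\ge q(1-q)^2 .
\]
By symmetry, $s=\PP(Y^m_m=1)\le3u$. On $\{Y^m_m=1\}$ the posterior covariance of the two bits is $q^3/s-u^2/s^2$. Hence
\[
\beta^Y(2m)\ge\frac{u^2}s-q^3\ge\frac{q(1-q)^2}3-q^3\ge\frac q6=\frac1{48\,m^3r(m)} .
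\]
For $r(t)=e^{t^\alpha}$ and $\theta>1/2$, it follows that $r(\theta n)\beta^Y(n)\to\infty$ along even $n$. We do not know whether the theorem holds at $\theta=1/2$ itself.

\subsubsection{Arbitrary observation records}\label{sec:pin}
In the log-concave models of \cite{DMR}, forgetting holds for every record. Our results do not recover that uniformity, and it is false under our hypotheses. The example below is a pinning model in its delocalized phase \cite{Gi}.

Let $\X=\{0,1,2,\dots\}$ and $Q(x,0)=Q(x,x+1)=1/2$, so that $Q$ satisfies Doeblin's condition. Let $\Y=\{0,1\}$ and
\[
g(0,1)=\frac1{56},\qquad g(x,1)=\frac12\Big(\frac x{x+1}\Big)^2\quad(x\ge1),\qquad g(x,0)=1-g(x,1).
\]
The likelihood is bounded above and below. Take $y_k=1$ for all $k$; the divergence rate of this record is at most $\log56$.

A path from $0$ with $j$ returns to $0$ consists of increasing runs with $m_0,\dots,m_j$ states, where $\sum m_i=n+1$. Up to a factor common to all paths, its weight is $28^{-j}\prod_iw(m_i)$, with $w(m)=m^{-2}$. Since $w*w\le8(\pi^2/6)\,w\le14w$, the paths with $j$ returns have total weight at most $2^{-j}w(n+1)$. Hence $\phi_{0,n}(\{n\})\ge1/2$.

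On the other hand, state $n$ cannot be reached from $1$ in exactly $n\ge1$ steps. So $\tv{\phi_{0,n}-\phi_{1,n}}\ge1/2$ for all $n$. Thus Theorem~\ref{th:geo} cannot be extended to all observation laws with a finite divergence rate.

\section{Non-ergodic signals}

\subsection{State-space models}
When the observations locate the signal, no ergodicity is needed and every finite divergence rate is allowed. Consider
\[
X_k=a(X_{k-1})+U_k\in\R^d,\qquad Y_k=b(X_k)+V_k\in\R^{d'},
\]
where $a$ and $b$ are measurable. The sequences $\{U_k\}$ and $\{V_k\}$ are i.i.d., and independent of each other and of $X_0$. We assume the following.
\begin{enumerate}
\item[(S1)] The noises have finite positive densities $p_U$ and $p_V$, and $p_U$ is bounded away from zero on bounded sets.
\item[(S2)] There are an integer $m\ge0$, a measurable map $\hat a$ and a finite function $\omega$ with this property. For all $R>0$ and $k>m$, if $|U_i|\le R$ and $|V_i|\le R$ for $k-m\le i\le k$, then
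\[
|a(X_k)-\hat a(Y_{k-m:k})|\le\omega(R).
\]
\end{enumerate}

\begin{thm}\label{th:ss}
Assume (S1) and (S2). For all $\xi$, $\xi'$ and $\PP_\star$,
\[
\limsup_n\frac1n\log\tv{\phi_{\xi,n}-\phi_{\xi',n}}<0,\qquad\PP_\star\text{-a.s.\ on }\{h_\xi\vee h_{\xi'}<\infty\}.
\]
Moreover, there is $c>0$ such that the left-hand side is at most $-c$, $\PP_{\xi_\star}$-a.s., for all $\xi$, $\xi'$ and $\xi_\star$.
\end{thm}

The proof is in Section~\ref{sec:ss}.

\subsection{Examples}

\subsubsection{Functional autoregression in noise}
Suppose that $|a(x)-a(x')|\le\omega_0(|b(x)-b(x')|)$ for a finite non-decreasing function $\omega_0$. This holds if $a$ is Lipschitz and $b$ has a Lipschitz inverse.

Choose points $x_j$ such that the $b(x_j)$ are dense in the range of $b$. Set $\hat a(y)=a(x_j)$, where $j$ is the first index with $|b(x_j)-y|\le\inf_x|b(x)-y|+1$. Then (S2) holds with $m=0$ and $\omega(R)=\omega_0(2R+1)$.

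For observations drawn from the model, this removes the comparison of tails required in \cite{DMR} and the logarithmic integrability conditions of \cite{DGLM}. Stability without a rate, for invertible $b$, was studied in \cite{vH08}.

\subsubsection{Observable linear models}
Let $a(x)=Ax$ and $b(x)=Bx$, where the pair $(A,B)$ is observable, and take $m=d-1$. Then $Y_{k-m:k}$ is an injective linear image of $X_{k-m}$, plus a linear function of the noises in that window. So (S2) holds. The matrix $A$ may be unstable, and the noise densities need not be log-concave or have any moments.

\section{Proofs}\label{sec:proofs}

\begin{proof}[Proof of Lemma~\ref{lem:div}]
(a) We have $\PE_\star[Z_{\xi,n}f_n^{-1}\PP_\xi(E_n\mid Y_{0:n})]\le\PP_\xi(E_n)$, where the integrand is zero if $Z_{\xi,n}=0$. By Markov's inequality and the Borel--Cantelli lemma, the integrand is eventually at most $n^2e^{-cn}$, $\PP_\star$-a.s. The claim follows.

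(b) The ratio $f_n/Z_{\xi,n}$ is a non-negative $\PP^Y_\xi$-martingale. It has a finite limit $\PP^Y_\xi$-a.s., and hence $\PP_\star$-a.s.

(c) Let $\PP^Y_\xi(D)=0$. Let $D_m$ be the set of $y_{m:\infty}$ for which the section of $D$ has positive $\mu^{\otimes m}$-measure. Since $g>0$, under any initial law $Y_{0:m-1}$ has a positive conditional density given $Y_{m:\infty}$. Hence $\PP_\xi(Y_{m:\infty}\in D_m)=0$, and
\[
\PP^Y_{\xi_\star}(D)\le\PP_{\xi_\star}(Y_{m:\infty}\in D_m)\le\tv{\xi_\star Q^m-\xi Q^m}\to0 .\qedhere
\]
\end{proof}

\subsection{Proof of Proposition~\ref{prop:split}}\label{sec:split}

Put $L=2\ell$. The first step adapts the classical construction of small sets from transition densities \cite[Section 5.2]{MT}.

\begin{lemma}\label{lem:glue}
Let $m_1,m_2$ be probability measures on $\X$ and let $k_1,k_2$ be non-negative functions on $\X^2$, all depending measurably on $y=y_{0:L}$. Suppose that for all $x$ and $w$,
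\[
K_{0,\ell}(x,dw)\ge k_1(x,w)m_1(dw),\qquad K_{\ell,L}(w,dz)\ge k_2(w,z)m_2(dz).
\]
Put
\[
A=\{x:m_1(k_1(x,\cdot)=0)<\tfrac13\},\qquad A'=\{z:m_1(k_2(\cdot,z)=0)<\tfrac13\}.
\]
There is a splitting function $\sigma$ such that $\sigma(x,y,z)>0$ for $m_2$-a.e.\ $z\in A'$, whenever $x\in A$ and $K_{0,L}(x,\X)<\infty$.
\end{lemma}

\begin{proof}
For such $x$, let $\alpha(x)=1/j$, where $j\ge1$ is the least integer with $m_1(k_1(x,\cdot)<1/j)<1/3$. Set $\alpha(x)=0$ for all other $x$. Define $\alpha'(z)$ in the same way from $k_2(\cdot,z)$ for $z\in A'$, and set it to zero elsewhere.

The set of $w$ with $k_1(x,w)\ge\alpha(x)$ and $k_2(w,z)\ge\alpha'(z)$ has $m_1$-measure at least $1/3$. Since $K_{0,L}=K_{0,\ell}K_{\ell,L}$, we obtain
\[
K_{0,L}(x,dz)\ge\tfrac13\,\alpha(x)\,\alpha'(z)\,m_2(dz).
\]
Let $\sigma(x,y,\cdot)$ be a $[0,1]$-valued density of the right-hand side with respect to the left-hand side, with $\sigma=0$ when $\alpha(x)=0$. The right-hand side gives no mass to $\{z:\sigma(x,y,z)=0\}$, which proves the claim.
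\end{proof}

We use the following elementary fact. If $\Gamma,\Gamma'$ are probability measures and $f$ is the density of the $\Gamma'$-absolutely continuous part of $\Gamma$, then both $\Gamma'(f=0)$ and the mass of the singular part are at most $\tv{\Gamma-\Gamma'}$. Note also that $K_{i,j}(X_i,\X)$ is the conditional density of $Y_{i+1:j}$ given $X_i$, so it is $\PP_\pi$-a.s.\ finite.

\begin{proof}[Proof of (a)]
Let $q(x,\cdot)$ be the density of the $\pi$-absolutely continuous part of $Q^\ell(x,\cdot)$. Then $\pi\otimes\pi(q=0)\le\beta(\ell)$. Disintegrating the signal path with respect to its end point gives
\[
K_{0,\ell}(x,dw)=c_1(x,w)Q^\ell(x,dw),\qquad K_{\ell,L}(w,dz)=c_2(w,z)Q^\ell(w,dz).
\]
Here $c_1$ and $c_2$ are averages of products of values of $g$, so they are positive.

Apply Lemma~\ref{lem:glue} with $m_1=m_2=\pi$ and $k_i=(c_i\wedge1)q$. The sets $A$ and $A'$ do not depend on $y$. By Markov's inequality, each has $\pi$-measure at least $1-3\beta(\ell)$.

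Outside a set $\Sigma\subset\X^2$ of probability at most $\beta(L)\le\beta(\ell)$, the law of $(X_0,X_L)$ is absolutely continuous with respect to $\pi\otimes\pi$. Restricted to $\{(X_0,X_L)\notin\Sigma\}$, the law of $(X_0,Y_{0:L},X_L)$ is therefore absolutely continuous with respect to $\pi\otimes\mu^{\otimes(L+1)}\otimes\pi$. Thus $\sigma>0$ a.s.\ on the event
\[
\{X_0\in A,\ X_L\in A',\ (X_0,X_L)\notin\Sigma\}.
\]
The defect is at most $7\beta(\ell)$.
\end{proof}

\begin{proof}[Proof of (b)]
Set $\sigma=0$ if $y$ is not admissible for $\pi$. Otherwise, let $m_0,m_1,m_2$ be the laws of $X_0,X_\ell,X_L$ under $\PP_\pi(\,\cdot\mid y)$. Let $t_{ij}$ be the distance between the posterior law of the corresponding pair and $m_i\otimes m_j$. The posterior is Markov, so $t_{02}\le t_{01}$.

Let $k_1(x,\cdot)$ be the density of the $m_1$-absolutely continuous part of $K_{0,\ell}(x,\cdot)$ if this measure is finite, and zero otherwise. Define $k_2$ in the same way from $K_{\ell,L}$ and $m_2$. Let $\sigma$ be given by Lemma~\ref{lem:glue}.

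For $\PP^Y_\pi$-almost every $y$, the posterior law of $(X_0,X_\ell)$ is absolutely continuous with respect to $m_0(dx)K_{0,\ell}(x,dw)$. Its $m_0\otimes m_1$-absolutely continuous part therefore vanishes on $\{k_1=0\}$. Hence $m_0\otimes m_1(k_1=0)\le t_{01}$, and likewise $m_1\otimes m_2(k_2=0)\le t_{12}$. By Markov's inequality,
\[
m_0\otimes m_2(\sigma=0)\le m_0(A^c)+m_2(A'^c)\le3t_{01}+3t_{12}.
\]
The posterior probability of $\{\sigma=0\}$ exceeds this by at most $t_{02}$. So the defect is at most $\PE_\pi(4t_{01}+3t_{12})$.

It remains to show that $\PE_\pi t_{01}$ and $\PE_\pi t_{12}$ are at most $2\beta^Y(\ell)$. Put
\[
\Lambda=\Law(X_0\mid X_\ell,Y_{0:L})=\Law(X_0\mid X_\ell,Y_{0:\ell}),\qquad\Lambda_0=\Law(X_0\mid Y_{0:\ell}).
\]
Then $\PE_\pi\tv{\Lambda-\Lambda_0}=\beta^Y(\ell)$ and $m_0=\PE_\pi[\Lambda\mid Y_{0:L}]$. By the triangle inequality and Jensen's inequality,
\[
\PE_\pi t_{01}=\PE_\pi\tv{\Lambda-m_0}\le\PE_\pi\tv{\Lambda-\Lambda_0}+\PE_\pi\tv{\PE_\pi[\Lambda-\Lambda_0\mid Y_{0:L}]}\le2\beta^Y(\ell).
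\]
For $t_{12}$, argue in the same way with $\Lambda=\Law(X_L\mid X_\ell,Y_{\ell:L})$ and $\Lambda_0=\Law(X_L\mid Y_{\ell:L})$, and use stationarity.
\end{proof}

\subsection{A deviation inequality}

The next lemma is of Fuk--Nagaev type. Related inequalities are in \cite{Rio,DGM08,DeG,DeGM}, and the telescoping step is a Lindeberg-type device of the kind used in \cite{Rio}. We need a version that applies to every rate and loses almost nothing in the time scale, so we give a proof.

\begin{lemma}\label{lem:dev}
Let $\{W_k\}_{k\ge1}$ be a Markov chain on a standard Borel space, with kernel $P$, invariant probability $\varpi$ and any initial law. Put
\[
\Delta_m(w)=\tv{P^m(w,\cdot)-\varpi},\qquad u_m=\varpi(\Delta_m),\qquad v_m=\tv{\Law(W_m)-\varpi}.
\]
Let $0<\eps\le1/4$ and $\varpi(B)\le\eps$. Let the integer $M\ge1$ and $\lambda\in(0,\eps/4]$ satisfy
\begin{equation}\label{eq:small}
\lambda\sum_{m=1}^Me^{\lambda m}u_m\le\eps^2/16 .
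\end{equation}
Then for all $N\ge1$ and $\tau\ge0$,
\[
\PP\Big(\sum_{k=1}^N\1_B(W_k)\ge3\eps N+\tau\Big)\le\Big(1+\lambda\sum_{m=1}^Me^{\lambda m}v_m\Big)e^{-\lambda\tau}+\frac{v_M}\eps+\frac{8u_M}{\eps^2}.
\]
\end{lemma}

\begin{proof}
Both $\Delta_m(w)$ and $v_m$ are non-increasing in $m$. Define
\[
G=B^c\cap\Big\{\lambda\sum_{m=1}^Me^{\lambda m}\Delta_m\le\frac\eps4\Big\}\cap\Big\{\Delta_M\le\frac{4u_M}\eps\Big\}.
\]
By Markov's inequality, $q:=\varpi(G)\ge1-3\eps/2$. Put
\begin{gather*}
\gamma=1-2\eps\ge\tfrac12,\qquad I_k=\1_G(W_k),\qquad S_k=\gamma k-\sum_{i=1}^kI_i,\\
\varphi(s)=e^{\lambda\min(s,\tau)},\qquad\Phi(s)=\int_{-\infty}^s\varphi(t)\,dt .
\end{gather*}
We have $0\le\varphi'\le\lambda\varphi$ almost everywhere, and $\varphi(s+t)\le e^{\lambda t}\varphi(s)$ for $t\ge0$.

Since $|S_k-S_{k-1}|\le1$, $e^\lambda\le2$ and $\gamma+\lambda\le q-\eps/4$, Taylor's formula gives
\begin{equation}\label{eq:taylor}
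\begin{split}
\Phi(S_k)-\Phi(S_{k-1})&\le\varphi(S_{k-1})(\gamma-I_k+\lambda)\\
&\le\varphi(S_{k-1})(q-I_k)-\tfrac\eps4\varphi(S_{k-1}).
\end{split}
\end{equation}

Set $D_{j,m}=\varphi(S_{j-1}+\gamma m)-\varphi(S_{j-1}+\gamma m-1)\ge0$. Telescoping the terms $\varphi(S_j+\gamma(k-1-j))$, $0\le j\le k-1$, yields
\[
\varphi(S_{k-1})=\varphi(\gamma(k-1))-\sum_{j=1}^{k-1}I_jD_{j,k-j}.
\]
The $j$-th summand depends only on $W_{1:j}$. By the Markov property,
\begin{equation}\label{eq:cov}
\PE[\varphi(S_{k-1})(q-I_k)]\le\varphi(\gamma(k-1))v_k+\sum_{j=1}^{k-1}\PE[I_jD_{j,k-j}\Delta_{k-j}(W_j)].
\end{equation}

We bound $D_{j,m}$ in two ways. First, $D_{j,m}\le\lambda e^{\lambda m}\varphi(S_{j-1})$. Second, since $\gamma\ge1/2$, a real number lies in at most two of the intervals $(S_{j-1}+\gamma m-1,\,S_{j-1}+\gamma m]$. Hence $\sum_mD_{j,m}\le2\int\varphi'=2e^{\lambda\tau}$. Use the first bound for $m\le M$ and the second for $m>M$. The definition of $G$ then gives
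\[
I_j\sum_{m\ge1}D_{j,m}\Delta_m(W_j)\le\frac\eps4\varphi(S_{j-1})+\frac{8u_M}\eps e^{\lambda\tau}.
\]
We also have
\[
\sum_{k=1}^N\varphi(\gamma(k-1))v_k\le\sum_{m=1}^Me^{\lambda m}v_m+Ne^{\lambda\tau}v_M .
\]

Now take expectations in \eqref{eq:taylor}, sum over $k\le N$, and insert \eqref{eq:cov}. The terms $\frac\eps4\PE\varphi(S_{j-1})$ are absorbed by the negative terms in \eqref{eq:taylor}. Since $\Phi(0)=1/\lambda$,
\[
\PE\,\Phi(S_N)\le\frac1\lambda+\sum_{m=1}^Me^{\lambda m}v_m+Ne^{\lambda\tau}\Big(v_M+\frac{8u_M}\eps\Big).
\]
On the event in the statement we have $S_N\ge\tau+\eps N$, because $G\subset B^c$. Finally, $\Phi(\tau+\eps N)=e^{\lambda\tau}(\lambda^{-1}+\eps N)$, and Markov's inequality completes the proof.
\end{proof}

\subsection{Proofs of Theorems~\ref{th:crit}, \ref{th:geo} and \ref{th:sub}}\label{sec:main}

Fix a splitting function $\sigma$ of length $L$. The blocks
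\[
W_k=(X_i,Y_i)_{(k-1)L\le i\le kL},\qquad k\ge1,
\]
form a Markov chain. Its invariant law $\varpi$ is the law of $W_1$ under $\PP_\pi$. For $m\ge2$, the block $W_m$ is generated from $X_{(m-1)L}$ by a fixed kernel. So under $\PP_\xi$, in the notation of Lemma~\ref{lem:dev},
\begin{equation}\label{eq:uv}
u_m\le\beta((m-1)L),\qquad v_m\le\tv{\xi Q^{(m-1)L}-\pi}\qquad(m\ge2),
\end{equation}
while $u_1,v_1\le1$.

Regard $\sigma$ as a function of a block, and put
\[
B=\{\sigma<\delta\},\qquad E_N=\Big\{\sum_{k=1}^N\1_B(W_k)\ge(\tfrac12-\eps)N\Big\}.
\]
As $\delta\downarrow0$, $\varpi(B)$ decreases to the defect of $\sigma$. Inequality \eqref{eq:path} holds with $E=E_N$ whenever $NL\le n$. Apply it to $\delta_x$ and $\pi$, and integrate against $\pi(dx)\PP_x$. Each of the two posterior probabilities averages to $\PP_\pi(E_N)$, so
\begin{equation}\label{eq:mean}
\beta^Y(n)\le(1-\delta^2)^{2\eps N}+2\,\PP_\pi(E_N).
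\end{equation}
Unless stated otherwise, $N=\lfloor n/L\rfloor$ below.

\begin{proof}[Proof of Theorem~\ref{th:crit}]
Proposition~\ref{prop:split}(b) gives (i)$\Rightarrow$(iv) and (ii)$\Rightarrow$(iii). The implications (i)$\Rightarrow$(ii) and (iv)$\Rightarrow$(iii) are immediate.

Assume (iii), and choose $\delta$ and $\eps$ with $\varpi(B)<1/2-\eps$. By \eqref{eq:uv}, the stationary chain $\{W_k\}$ is mixing. The ergodic theorem gives $\PP_\pi(E_N)\to0$, and (i) follows from \eqref{eq:mean}.

If $g>0$, then (iv) holds by Proposition~\ref{prop:split}(a).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:geo}]
Take $\eps=1/10$. By Theorem~\ref{th:crit}(iv), we can choose $\sigma$ and $\delta$ with $\varpi(B)\le\eps$. By \eqref{eq:uv}, $u_m$ and $v_m$ are $O(e^{-c_0m})$.

Choose $\lambda\le\min(\eps/4,c_0/2)$ so small that \eqref{eq:small} holds for all $M$. This choice does not involve $\xi$. Lemma~\ref{lem:dev} with $M=N$ and $\tau=N/10$ gives
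\[
\PP_\xi(E_N)=O(e^{-\lambda N/10}).
\]
The same holds for $\xi'$ and for $\pi$. Set
\[
c=L^{-1}\min\{\lambda/10,\ -2\eps\log(1-\delta^2)\}.
\]
The first assertion follows from \eqref{eq:mean}. The second follows from \eqref{eq:path} and Lemma~\ref{lem:div}(a).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:sub}]
Choose $\eps>0$ with $\theta<1/2-5\eps$, and then $\sigma$ and $\delta$ with $\varpi(B)\le\eps$. The function $\psi$ is subadditive because $\psi(t)/t$ is non-increasing. So \eqref{eq:uv} gives $u_m,v_m\le Ce^{-\psi(mL)}$ for all $m\ge1$. For large $N$, put
\[
\tau=(\tfrac12-4\eps)N,\qquad M=\lfloor(\tfrac12-5\eps)N\rfloor,\qquad\lambda=\psi(ML)/\tau .
\]
Then $\lambda\to0$ as $N\to\infty$, and $M/\tau\le1-2\eps$.

For $m\le M$ we have $\psi(ML)/M\le\psi(mL)/m$, so $\lambda m\le(1-2\eps)\psi(mL)$. Consequently
\[
\lambda m-\psi(mL)\le-2\eps\psi(mL)\le-\eps\lambda m-\eps\psi(mL).
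\]
For any fixed $m_0$, it follows that
\[
\lambda\sum_{m=1}^Me^{\lambda m}(u_m+v_m)\le2C\Big(\lambda m_0+\eps^{-1}e^{-\eps\psi(m_0L)}\Big).
\]
Since $\psi$ is unbounded, the left-hand side tends to $0$ as $N\to\infty$. Thus Lemma~\ref{lem:dev} applies for large $N$. As $ML\ge\theta n$ for large $n$, it gives
\begin{equation}\label{eq:sub}
\PP_\xi(E_N)=O(e^{-\psi(ML)})=O(1/r(\theta n)).
\end{equation}
The same holds for $\xi'$ and for $\pi$. The term $(1-\delta^2)^{2\eps N}$ is $o(1/r(n))$, so \eqref{eq:mean} proves the bound on $\beta^Y$.

By \eqref{eq:sub}, $r(\theta n)\PP_\xi(E_N\mid Y_{0:n})$ is bounded in $\PP_\xi$-probability. By absolute continuity it is also bounded in $\PP_\star$-probability. The same is true for $\xi'$, and \eqref{eq:path} gives the second assertion.

For the last assertion, carry out the construction above for some $\theta'\in(\theta,1/2)$. Let $1<\rho<\theta'/\theta$, $n_j=\lceil\rho^j\rceil$ and $N_j=\lfloor n_j/L\rfloor$. Doob's maximal inequality and \eqref{eq:sub} give
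\[
\PP_\xi\Big(\sup_{n\ge n_j}\PP_\xi(E_{N_j}\mid Y_{0:n})>\frac{j^{3/2}}{r(\theta'n_j)}\Big)=O(j^{-3/2}).
\]
Only finitely many of these events occur, $\PP_\xi$-a.s.\ and hence $\PP_\star$-a.s. The same holds for $\xi'$. For large $j$ and $n_j\le n<n_{j+1}$, we have $\theta'n_j\ge\theta n$ and $j=O(\log n)$. Applying \eqref{eq:path} with $N=N_j$ completes the proof.
\end{proof}

\section{Proof of Theorem~\ref{th:ss}}\label{sec:ss}

Fix an integer $R\ge1$. Call a time $i\ge1$ \emph{large} if one of $|U_i|$, $|V_i|$ and $p_U(U_i)$ exceeds $R$. These events are independent. Their common probability $\kappa(R)$ does not depend on the initial law, and $\kappa(R)\to0$ as $R\to\infty$. Put
\[
\eta=\inf\{p_U(u):|u|\le2\omega(R)+R\}>0 .
\]
For $k\le m+1$, set $\sigma_k=0$. For $k\ge m+2$, put $\hat a_k=\hat a(y_{k-1-m:k-1})$ and
\[
\sigma_k(x,z)=\frac{\eta\;\1\{|a(x)-\hat a_k|\le\omega(R)\}\;\1\{|z-\hat a_k|\le\omega(R)+R\}}{p_U(z-a(x))} .
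\]
By the choice of $\eta$, we have $\sigma_k\le1$. Since $K_{k-1,k}(x,dz)=p_U(z-a(x))g(z,y_k)\,dz$, the function $\sigma_k$ splits $K_{k-1,k}$.

Suppose that $k\ge m+2$ and that none of the times $k-1-m,\dots,k$ is large. Then (S2) gives
\[
\sigma_k(X_{k-1},X_k)\ge\delta:=\min(\eta/R,1/2).
\]
Apply Theorem~\ref{th:path} with $L=1$, $N=n$ and $\eps=1/4$. Each large time affects at most $m+2$ values of $k$. For $n\ge8(m+1)$, the event $E$ therefore requires at least $n/(8m+16)$ large times in $\{1,\dots,n\}$. A union bound gives, for every $\xi$,
\[
\PP_\xi(E)\le2^n\kappa(R)^{n/(8m+16)}=:e^{-J(R)n},
\]
where $J(R)\to\infty$ as $R\to\infty$.

By \eqref{eq:path} and Lemma~\ref{lem:div}(a), $\PP_\star$-a.s.\ on $\{h_\xi\vee h_{\xi'}<\infty\}$ and simultaneously for all integers $R$,
\[
\limsup_n\frac1n\log\tv{\phi_{\xi,n}-\phi_{\xi',n}}\le\max\Big\{\tfrac12\log(1-\delta^2),\ h_\xi\vee h_{\xi'}-J(R)\Big\}.
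\]
The right-hand side is negative for large $R$. This proves the first assertion.

By (S1), the law of $(Y_0,X_1)$ is equivalent to Lebesgue measure for every initial law. Hence all the laws $\PP^Y_\xi$ are equivalent. For $\PP_\star=\PP^Y_{\xi_\star}$, Lemma~\ref{lem:div}(b) gives $h_\xi=h_{\xi'}=0$. Any fixed $R$ with $J(R)>0$ then provides the constant $c$. \qed

\end{document}
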